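\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\Z{{\mathbb Z}}\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}\newcommand\C{{\mathbb C}}
\newcommand\A{{\mathbb A}}\newcommand\Af{\A_f}
\newcommand\e{{\rm e}}\newcommand\KN{{\rm K}(N)}
\newcommand\cA{{\mathcal A}}\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}\newcommand\cI{{\mathcal I}}
\newcommand\cM{{\mathcal M}}\newcommand\cS{{\mathcal S}}
\newcommand\Or{\operatorname{O}}\newcommand\SO{\operatorname{SO}}
\newcommand\GL{\operatorname{GL}}\newcommand\Ind{\operatorname{Ind}}
\newcommand\res{\operatorname{res}}\newcommand\BL{\operatorname{Borch}}
\newcommand\Ot{\widetilde{\rm O}{}^+}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The basis problem for paramodular Borcherds products}
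\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at every level, each antisymmetric paramodular cusp form of weight~$12$ is a linear combination of holomorphic Borcherds products indexed by vectors in the Niemeier lattices. Harmonic derivatives give all higher weights. Consequently every weight~$2$ paramodular cusp form is a linear combination of explicit meromorphic Borcherds products of its own weight and level.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the linear span of paramodular Borcherds products. Level~$461$ illustrates the question. The space $\cS_2({\rm K}(461))$ has one nonlift eigenform~$f_{461}$, in agreement with the paramodular conjecture of A.~Brumer and K.~Kramer \cite{BK}. The algorithm of C.~Poor, J.~Shurman, and D.~Yuen \cite{PSY} shows that all the Borcherds products in this space are Gritsenko lifts, and those authors reached $f_{461}$ by tracing down from level~$922$ \cite{PSY2}. Our results imply that nevertheless
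$$
f_{461}=\sum_{L,v}c_{L,v}\,\BL(\vartheta_{L,v}/\Delta-\psi),
\qquad
\vartheta_{L,v}(\tau,z)=\sum_{x\in L}q^{(x,x)/2}\zeta^{(x,v)},
$$
for some constants $c_{L,v}$. Here $L$ runs through the $24$ Niemeier lattices, and $v\in L$ runs through the {\em regular\/} vectors of norm $(v,v)=2\cdot461$, regular meaning primitive and orthogonal to no root of~$L$. The weight~$0$ Jacobi form $\psi$ is given in section~\ref{secApp}. Each summand is a meromorphic Borcherds product of weight~$2$ and level~$461$. The same construction works at every level.

Earlier constructions of paramodular Borcherds products give particular forms or particular families \cite{GPY,GPY2,GW}. The algorithm of \cite{PSY} lists all the cuspidal products of one weight and level, and it was built in order to span spaces and to construct nonlifts. Whether the products suffice for these purposes has had to be decided by a computation at each level. We know of no earlier theorem that Borcherds products span a Fricke eigenspace of paramodular cusp forms at all levels. By analogy with theta series \cite{Bo83}, we call this the basis problem for Borcherds products.

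Our products come from R.~Borcherds's form $\Phi_{12}$ on $\Or(2,26)$ \cite{B}. By V.~Gritsenko \cite{Gr}, for every Niemeier lattice~$L$ this form is, up to sign, the Borcherds product of the Jacobi theta series of~$L$ divided by~$\Delta$. Write its Fourier expansion as $\sum a_L(n,x,m)\,\e(n\tau+(x,\mathfrak z)+m\omega)$, where $\e(w)=e^{2\pi iw}$. For a primitive $v\in L$ of norm~$2N$ and a homogeneous harmonic polynomial~$P$ on~$v^\perp$, evaluated on~$L$ by orthogonal projection, put
$$
\Phi_{L,v,P}=\sum_{n,x,m}a_L(n,x,m)P(x)\,q^n\zeta^{(x,v)}\xi^{mN},
\qquad q=\e(\tau),\ \zeta=\e(z),\ \xi=\e(\omega).
$$
For $P=1$ this is $\pm\BL(\vartheta_{L,v}/\Delta)$ if $v$ is regular, and it is $0$ otherwise. These specializations also appear in \cite{HK}. As in \cite{PSY}, a paramodular form of weight~$k$ is {\em antisymmetric\/} if its Fricke eigenvalue is~$-(-1)^k$. The antisymmetric forms are thus the Fricke eigenspace that contains no Gritsenko lifts.

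\begin{theorem}\label{thmA}
Let $N$ be any positive integer.
\begin{enumerate}
\item The holomorphic products $\BL(\vartheta_{L,v}/\Delta)$, with $v$ regular of norm~$2N$, span a subspace of $\cM_{12}(\KN)^-$ that contains $\cS_{12}(\KN)^-$. If $N$ is prime then they span $\cM_{12}(\KN)^-$.
\item For every $k>12$, the forms $\Phi_{L,v,P}$, with $v$ primitive of norm~$2N$ and $\deg P=k-12$, span the space of antisymmetric forms in $\cS_k(\KN)$.
\end{enumerate}
\end{theorem}

Division by a fixed product reaches the low weights, with both Fricke signs.

\begin{theorem}\label{thmB}
Let $k\in\{2,3,4\}$, $N\ge20$, and $\epsilon=\pm1$. There is an explicit weakly holomorphic Jacobi form $\psi$ of weight~$0$ and index~$N$ such that every element of $\cS_k(\KN)^\epsilon$ is a linear combination of the meromorphic weight~$k$ products $\BL(\vartheta_{L,v}/\Delta-\psi)$, with $v$ regular of norm~$2N$.
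\end{theorem}

Since $\cS_2(\KN)=0$ for $N<37$ \cite{BPY}, the theorem covers every weight~$2$ cusp form, and so every form that enters the paramodular conjecture. Level~$461$ shows that holomorphic cuspidal products would not suffice. If instead we let the level grow, then holomorphic products give all large weights and both signs.

\begin{theorem}\label{thmC}
Every cusp form of weight $k\ge12$ for $\KN$ or for $\Gamma_0^{(2)}(N)$ is a linear combination of holomorphic weight~$k$ Borcherds products for a subgroup of finite index.
\end{theorem}

The proof treats $\Phi_{12}$ as a kernel function for $\Or(2,3)\times\Or(23)$. The idea of restricting a lift to obtain a kernel is T.~Ikeda's, for Siegel modular forms \cite{Ik}, and H.~Atobe developed its local theory \cite{At}. We face two problems. The global problem is to show that no cusp form is orthogonal to all pullbacks of $\Phi_{12}$ of all levels. Here we use that $\Phi_{12}$ is not a cusp form; compare \cite{MS}. We show that its pullbacks to $\Or(2,4)$ span a space containing all the Klingen Eisenstein series attached to~$\Delta$. These detect cusp forms on $\Or(2,3)$ through an integral of the kind studied by M.~Furusawa \cite{Fu}. The local problem is to return to the given level. For this we use the orbit decomposition of the doubling method \cite{GPR,KR}, together with an estimate that is uniform in the lattice.

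Sections~\ref{secMod} and~\ref{secBor} give background and identify the Hecke module generated by~$\Phi_{12}$. Section~\ref{secKli} produces the Eisenstein series, and section~\ref{secDet} solves the global problem. Section~\ref{secLev} solves the local problem. Section~\ref{secSpan} proves a spanning theorem for general lattices, which contains Theorem~\ref{thmA}. Section~\ref{secApp} proves Theorems~\ref{thmB} and~\ref{thmC}.

\section{Modular forms\label{secMod}}

\subsection{Definitions}

Let $V_1$ be a rational quadratic space of signature $(2,n)$ that contains a totally isotropic plane, and write $Q(x)=(x,x)/2$. Let $\cA(V_1)$ be a component of $\{Z\in V_1\otimes\C:(Z,Z)=0,\ (Z,\bar Z)>0\}$, and let $\Or^+(V_1)$ be its stabilizer in the rational orthogonal group. Modular forms of weight~$k$ are holomorphic functions on~$\cA(V_1)$, homogeneous of degree~$-k$, with the usual conditions at the cusps.

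Isotropic vectors $c,c'$ with $(c,c')=1$ give tube coordinates
$$
Z(z)=c'+z-Q(z)c,\qquad z\in V_0\otimes\C,\quad V_0=\langle c,c'\rangle^\perp,
$$
with ${\rm Im}\,z$ in the positive cone. For $x\in V_0$, the translation $n_x$ is the isometry such that $n_xZ(z)=Z(z+x)$. Let $I=\langle c,y\rangle$ be an isotropic plane, with $y$ on the boundary of the positive cone. The {\em boundary value\/} of a modular form $f$ at~$I$ is
$$
f_I(Z(z))=\lim_{t\to\infty}f(Z(z+ity)).
$$
It depends only on~$I$, and it commutes with restriction to subspaces that contain~$I$. The form $f$ is a cusp form exactly when all its boundary values vanish.

Let $\Af$ denote the finite adeles, and put $G_1=\Or(V_1)$. Let $\cM_k(V_1)$ be the space of functions $f(Z,h)$ on $\cA(V_1)\times G_1(\Af)$ that are modular forms of weight~$k$ in~$Z$, are right invariant under an open subgroup in~$h$, and satisfy
$$
f(\gamma Z,\gamma h)=\det(\gamma)f(Z,h),\qquad\gamma\in\Or^+(V_1).
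$$
We write $f(Z(z),h)=\sum_wa_f(w,h)\,\e((w,z))$. Under right translation, the subspace $\cS_k(V_1)$ of cusp forms is an admissible unitary $G_1(\Af)$-module, and so it is semisimple.

\subsection{Paramodular forms\label{secPara}}

For an even lattice $\Lambda$ of signature $(2,3)$, let $\Ot(\Lambda)$ be the subgroup of $\Or^+(\Lambda)$ that acts trivially on $\Lambda^\vee/\Lambda$. Let $U$ be the hyperbolic plane, and let $\Lambda_N=2U\oplus\langle-2N\rangle$. The determinant~$1$ subgroup of $\Ot(\Lambda_N)$ is $\KN/\{\pm1\}$. The other coset contains the reflection that exchanges $\tau$ and~$N\omega$ \cite{GH}. Thus the antisymmetric paramodular forms are the modular forms for $\Ot(\Lambda_N)$ with character~$\det$.

\section{The Borcherds form\label{secBor}}

\subsection{Boundary values}

Let $M_0$ be the even unimodular lattice of signature $(2,26)$, let $V=M_0\otimes\Q$, and let $G=\Or(V)$. The letter $M$ always denotes an even unimodular lattice in~$V$. The form $\Phi_{12}$ has weight~$12$ and character $\det$ under $\Or^+(M_0)$. Hence there is a unique family $\Phi_M$ with $\Phi_{M_0}=\Phi_{12}$ and
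$$
\Phi_{\gamma M}(\gamma Z)=\det(\gamma)\Phi_M(Z),\qquad\gamma\in\Or^+(V).
$$

View $\Delta=\sum\tau(n)q^n$ as a weight~$12$ function of lattices in~$\C$. For a totally isotropic lattice $J\subset V$ of rank~$2$, let $\Delta(J,Z)$ be its value on $\{(x,Z):x\in J\}$. The sum side of Borcherds's denominator identity (\cite{B}; see \cite[\S1]{Gr}) says that for every nonzero isotropic vector~$c$,
\begin{equation}\label{denom}
\Phi_M(Z)=\sum_{I\ni c}\sigma_M(I)\,\Delta(I\cap M,Z).
\end{equation}
The sum is over isotropic planes. The coefficient $\sigma_M(I)$ is $\pm1$ if the Niemeier lattice $M_I=(I^\perp\cap M)/(I\cap M)$ is the Leech lattice, and it is $0$ otherwise.

The term of \eqref{denom} indexed by~$I$ is the boundary value at~$I$, so it does not depend on~$c$. Two lattices $M$ that give the same lattice $M_I\subset I^\perp/I$ are related by an element of $\SO^+(V)$ that preserves $I$ and acts trivially on $I^\perp/I$. Therefore $\sigma_M(I)=\sigma(M_I)$, where the function $\sigma$ on Niemeier lattices in $I^\perp/I$ satisfies $\sigma(\gamma L)=\det(\gamma)\sigma(L)$.

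\subsection{Pullbacks\label{secPull}}

Let $W\subset V$ have signature $(2,3)$, and let $P$ be a harmonic polynomial of degree~$j$ on~$W^\perp$. If $P=(x,\cdot)^j$ with $x\in W^\perp\otimes\C$ isotropic, put
$$
(\partial_Pf)(Z)=(2\pi i)^{-j}\frac{d^j}{dt^j}f(Z+tx)\Big|_{t=0},\qquad Z\in\cA(W),
$$
and extend linearly in~$P$. In tube coordinates with $c,c'\in W$, this operator multiplies $\e((\lambda,z))$ by $P(\lambda)$ and then restricts to~$W$. It commutes with $\Or^+(W)$ and raises the weight by~$j$. For $j>0$ it takes modular forms to cusp forms. Indeed, a vector $\lambda$ with $Q(\lambda)\ge0$ whose projection to~$W$ is isotropic has projection~$0$ to~$W^\perp$.

Let $\Lambda=M\cap W$. Elements of $\Ot(\Lambda)$ extend to~$M$ by the identity on~$W^\perp$. So $\partial_P\Phi_M$ is a modular form for $\Ot(\Lambda)$ with character~$\det$. For $P=1$ it is a constant multiple of a Borcherds product for~$\Lambda$ \cite{Ma}. If $\Lambda=\Lambda_N$ then $M=2U\oplus L(-1)$ and $\partial_P\Phi_M=\pm\Phi_{L,v,P}$, for a primitive $v\in L$ of norm~$2N$.

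\subsection{The Hecke module}

Write $\tau(p)=p^{11/2}(\alpha_p+\alpha_p^{-1})$. By Deligne's theorem $|\alpha_p|=1$, and $\alpha_p\ne\pm1$ because $\tau(p)$ is rational. Let $\chi$ be the unramified character of $\Q_p^\times$ with $\chi(p)=\alpha_p$. Let $\nu=|\cdot|_p$ and $\beta=\alpha_pp^{-13/2}$. Thus $\chi$ is unitary and $\chi\ne\chi^{-1}$. We use Frobenius reciprocity and the geometric lemma \cite{BZ,Ca} freely.

Let $\Pi_p$ be the space of smooth functions $F$ on totally isotropic rank~$14$ lattices $J\subset V\otimes\Q_p$ such that
$$
F(J')=\beta^{-\ell}F(J)\qquad\text{whenever }[J:J']=p^\ell.
$$
This is the representation of $G(\Q_p)$ unitarily induced from the character $\chi\circ\det$ of~$\GL_{14}$. Because $\chi\ne\chi^{-1}$, that character occurs only once in the Jacquet module, and so $\Pi_p$ is irreducible. Let $1_{M_p}\in\Pi_p$ take the value~$1$ on $X\cap M_p$ for every maximal isotropic subspace~$X$. The restricted tensor product $\Pi=\bigotimes'_p\Pi_p$ is spanned by the vectors $1_M=\bigotimes_p1_{M_p}$.

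\begin{proposition}
There is a linear map $\Psi$ on~$\Pi$ such that $\Psi(1_M)=\Phi_M$ for all~$M$.
\end{proposition}

\begin{proof}
G.~Chenevier and J.~Lannes \cite[\S7.5]{CL} show that $\sigma$ is a Hecke eigenform for $\Or_{24}$ with standard parameter $\Delta_{11}[12]$. This means that its Satake parameter at~$p$ consists of the numbers $\alpha_p^{\pm1}p^j$ for $j=-\frac{11}2,-\frac92,\dotsc,\frac{11}2$.

The function $M\mapsto\sigma(M_I)\Delta(I\cap M,Z)$ is the spherical vector of a representation induced from the stabilizer of~$I$. The modulus character is $|\det|^{25}$, and $\Delta(pJ,Z)=p^{-12}\Delta(J,Z)$, so the factor $\GL(I)$ contributes the four numbers $\alpha_p^{\pm1}p^{\pm13/2}$. By \eqref{denom}, $M\mapsto\Phi_M$ is therefore a Hecke eigenfunction with parameter $\alpha_p^{\pm1}p^j$, $|j|\le\frac{13}2$. This is the parameter of~$\Pi_p$.

The form $\Phi_{12}$ is square integrable. Indeed, it is bounded in tube coordinates on a Siegel set, where its Petersson integral is then dominated by $\int_{t\gg y\gg1}(ty)^{12-26}y^{24}\,dt\,dy<\infty$. So the functions $(Z,g)\mapsto\Phi_{gM}(Z)$ span a unitary $G(\Af)$-module generated by a spherical eigenvector. Their Gram matrix and that of the $1_M$ are given, up to a scalar, by the same zonal spherical function. Hence the two families satisfy the same linear relations. Now set $g=1$.
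\end{proof}

For $V_1\subset V$ as in section~\ref{secMod}, we obtain a map of $G_1(\Af)$-modules
$$
\res:\Pi\longrightarrow\cM_{12}(V_1),\qquad(\res F)(Z,h)=\Psi(hF)(Z).
$$
Similarly, define $\partial_PF\in\cM_{12+j}(W)$ by $(\partial_PF)(Z,h)=\partial_P\Psi(hF)(Z)$.

\section{Klingen Eisenstein series\label{secKli}}

\subsection{Boundary data}

Let $V_1\subset V$ have signature $(2,n)$ with $n\in\{2,3,4\}$. Suppose that $V_1=I\oplus B\oplus I'$, where $I$ and~$I'$ are dual isotropic planes, orthogonal to the negative definite space~$B$. The stabilizer $G_I\subset G_1$ of~$I$ has Levi factor $\GL(I)\times\Or(B)$ and modulus character $|\det|^{n-1}$.

Let $\cD$ be the irreducible $\GL(I)(\Af)$-module spanned by the functions $(Z,g)\mapsto\Delta(gJ,Z)$ for lattices $J\subset I$. Let $\cC(B)$ be the space of smooth functions $\kappa$ on $\Or(B)(\Af)$ such that $\kappa(\gamma t)=\det(\gamma)\kappa(t)$ for rational~$\gamma$. The quotient $[\Or(B)]=\Or(B)(\Q)\backslash\Or(B)(\Af)$ is compact, so $\cC(B)$ is a direct sum of irreducible unitary modules. Put
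$$
\cI=\Ind_{G_I(\Af)}^{G_1(\Af)}(\cD\otimes\cC(B)),
$$
with unnormalized induction, and view its elements as functions $b(Z,h)$.

\begin{lemma}\label{irred}
The module $\cI$ is semisimple and has no unitarizable constituent. Each of its submodules is induced from $\cD\otimes\cC'$ for a submodule $\cC'$ of~$\cC(B)$.
\end{lemma}

\begin{proof}
Fix a prime $p$ and an irreducible unitary representation $\rho$ of $\Or(B)(\Q_p)$, and put $s=(13-n)/2\ge9/2$. Restrict $\Ind(\cD_p\otimes\rho)$ to the quasi-split group $\SO(V_1)(\Q_p)$. The result is a sum of at most two normalized principal series, induced from characters
$$
\theta=(\chi\nu^s,\chi^{-1}\nu^s,\rho_0)
$$
or their conjugates under~$G_1(\Q_p)$, where $\rho_0$ is a unitary character of $\SO(B)$.

Such a $\theta$ is regular, because $\chi\ne\chi^{-1}$ and $s>0$. There is no reducibility in rank one. For the root of $\GL(I)$ this holds because $\chi^2\ne\nu^{\pm1}$. For every other root, the composite of $\theta$ with the coroot has real exponent $\pm s$ or~$\pm2s$. So the principal series of all the Weyl conjugates of~$\theta$ are isomorphic. An irreducible submodule then has all these conjugates in its Jacquet module, and hence it is everything. Thus $\Ind(\cD_p\otimes\rho)$ is semisimple.

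In its Jacquet module along~$G_I$, the only constituent on which the center of $\GL(I)$ has normalized real exponent~$2s$ is the inducing representation. By Frobenius reciprocity, $\Ind(\cD_p\otimes\rho)$ is therefore irreducible and determines~$\rho$. The exponent $-2s$ also occurs. Since $s>(n-1)/2$, some matrix coefficients are unbounded. The lemma follows on taking restricted tensor products and direct sums.
\end{proof}

For $b\in\cI$, form the Klingen Eisenstein series
$$
E(b)(Z,h)=\sum_{\gamma\in G_I^+(\Q)\backslash\Or^+(V_1)}\det(\gamma)\,b(\gamma Z,\gamma h),
$$
whose terms are indexed by the isotropic planes $\gamma^{-1}I$ in~$V_1$. The function $|\Delta|$ is bounded by a multiple of the $(-6)$-th power of the covolume, and $6>n-1$. So by Godement's criterion the series converges absolutely, with a majorant of moderate growth. As usual, $E(b)$ lies in $\cM_{12}(V_1)$ and has boundary value $b$ at~$I$. In particular, $E$ is injective and its image contains no nonzero cusp form.

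For any negative definite $B\subset V$ of dimension at most~$2$, let $\cC_0(B)\subset\cC(B)$ be the span of the functions $t\mapsto\sigma_{tM}(I)$ as $M$ varies. Here $I$ is an isotropic plane orthogonal to~$B$. The span is independent of~$I$, because $\Or^+(B^\perp)$ is transitive on such planes and commutes with~$t$.

\begin{lemma}\label{eis}
If $\cC_0(B)=\cC(B)$ then $E(\cI)\subset\res(\Pi)$.
\end{lemma}

\begin{proof}
For $F\in\Pi$, let $b_F(Z,h)=\Psi(hF)_I(Z)$. By \eqref{denom}, $F\mapsto b_F$ maps $\Pi$ to~$\cI$. Its image is induced from $\cD\otimes\cC_0(B)$ by Lemma~\ref{irred}, so it is onto. The difference $\res F-E(b_F)$ is a cusp form. Thus $\res(\Pi)$ is a submodule of $E(\cI)\oplus\cS_{12}(V_1)$ that projects onto the first summand. The two summands are semisimple with no common constituent, so $\res(\Pi)$ contains the first.
\end{proof}

\subsection{Localization\label{secLoc}}

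We will twice integrate $E(b)$ against an automorphic function on a subgroup $R\subset G_1$, and unfold. Let $S=R\cap G_I$. The rational $R$-orbit of~$I$ contributes an integral, modulo $S^+(\Q)$, over an archimedean domain times~$R(\Af)$. Suppose that the total converges absolutely and vanishes for all $b\in\cI$. Suppose also that no other rational orbit of planes meets the $R(\Af)$-orbit of~$I$. Then {\em the contribution of the orbit of~$I$, with $R(\Af)$ replaced by~$S(\Af)$, also vanishes for all~$b$.}

To see this, note that $\cI$ is stable under multiplication by locally constant functions on the compact space $G_I(\Af)\backslash G_1(\Af)$. The indicator function of a closed subset is a bounded pointwise limit of such functions. By dominated convergence, the total still vanishes when $b$ is cut off to a closed subset. Take the image of an open compact subgroup $K_0\subset R(\Af)$ that fixes the integrand. What remains is the integral over $S(\Af)K_0$. This is a positive multiple of the integral over $S(\Af)$ for left Haar measure.

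\subsection{All boundary data occur}

\begin{proposition}\label{alldata}
If $\dim B\le2$ then $\cC_0(B)=\cC(B)$.
\end{proposition}

\begin{proof}
We use induction on $r=\dim B$. The case $r=0$ holds because $\sigma\ne0$.

For $r\ge1$, write $B=\Q u\oplus B_1$ orthogonally. In $B^\perp$, choose a hyperbolic pair $c,c'$ and a vector $w$ orthogonal to both, lying in the positive cone, with $Q(w)=-Q(u)$. Put
$$
V_0=\Q w\oplus B,\qquad V_1=\langle c,c'\rangle\oplus V_0,\qquad y=w+u,\qquad I=\langle c',y\rangle.
$$
Then $V_1$ has signature $(2,r+1)$, and $G_I$ has Levi factor $\GL(I)\times\Or(B_1)$. By induction and Lemma~\ref{eis}, $E(\cI)\subset\res(\Pi)$.

For $f=\res1_M$ and $t\in\Or(B)(\Af)$, formula \eqref{denom} expresses $a_f(w,t)$ as a finite linear combination of the numbers $\sigma_{tM}(\langle c,w+x\rangle)$, where $x\in V_1^\perp$ and $Q(x)=-Q(w)$. The coefficients are independent of~$t$, because $t$ fixes these planes pointwise. So $t\mapsto a_f(w,t)$ lies in $\cC_0(B)$ for every $f\in\res(\Pi)$, and in particular for every $f=E(b)$.

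Suppose that a nonzero $\kappa\in\cC(B)$ is orthogonal to $\cC_0(B)$. After a right translation, $\kappa(1)\ne0$. Let $\e_\A$ be the character of $\Q\backslash\A$ with archimedean component~$\e$. For all $b\in\cI$,
$$
\int_{[\Or(B)]}\int_{V_0\backslash V_0(\A)}
E(b)\big(Z(iw+x_\infty),n_{x_f}t\big)\,\e_\A(-(w,x))\,\overline{\kappa(t)}\,dx\,dt=0.
$$
The domain is compact, so we may unfold. Let $R$ be the group generated by $\Or(B)$ and the translations~$n_x$.

An isotropic plane that does not contain~$c$ is not orthogonal to~$c$. So it has a translate that contains~$c'$, necessarily of the form $\langle c',w+u'\rangle$ with $u'\in B$ and $Q(u')=Q(u)$. By Witt's theorem, these planes form a single $R(\Q)$-orbit. The stabilizer of~$I$ is $S=\Or(B_1)\times\{n_{ay}\}$, which lies in the Levi factor of~$G_I$. The remaining planes contain~$c$, which $R$ fixes. Thus section~\ref{secLoc} applies.

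Put $m=(w,y)>0$. Choose $b$ to restrict on the Levi factor to $\delta\otimes\kappa_1$. Here $\kappa_1\ne0$ is the restriction of~$\kappa$ to $\Or(B_1)(\Af)$, and $\delta\in\cD$ comes from the lattice $\Z y+\Z mc'$, so that
$$
\delta(Z(z),1)=(y,z)^{-12}\sum_{\ell\ge1}\tau(\ell)\,\e\big(\ell mQ(z)/(y,z)\big).
$$
The integral over $[\Or(B_1)]$ gives $\|\kappa_1\|^2$. The integral over $a\in\Q\backslash\A$ selects the term $\ell=1$. For the rest, use coordinates $z=\omega y+\tau(w-u)/(2m)+\mathfrak z$ with $\mathfrak z\in B_1\otimes\C$. Then $(y,z)=\tau$, $Q(z)=\omega\tau+Q(\mathfrak z)$, and $(w,z)=m\omega+\tau/2$. Up to a nonzero factor, the remaining integral is
$$
\int_{{\rm Im}\,\tau=m}\int_{B_1\otimes\R}\tau^{-12}\,\e\Big(\frac{mQ(\mathfrak z)}\tau-\frac\tau2\Big)d\mathfrak z\,d\tau
=C\int_{{\rm Im}\,\tau=m}\tau^{-12+(r-1)/2}\,\e(-\tau/2)\,d\tau.
$$
The Gaussian integral gives $C\ne0$, and the last integral is nonzero by Hankel's formula for~$1/\Gamma$. This contradicts section~\ref{secLoc}.
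\end{proof}

\section{Detecting cusp forms\label{secDet}}

From now on, $W\subset V$ has signature $(2,3)$ and contains an isotropic plane. Put $H=\Or(W)$ and $H'=\Or(W^\perp)$, and let $k=12+j$ with $j\ge0$.

\begin{proposition}\label{global}
If $\varphi\in\cS_k(W)$ is orthogonal to $\partial_PF$ for all $F\in\Pi$ and all harmonic $P$ of degree~$j$, then $\varphi=0$.
\end{proposition}

\begin{proof}
Suppose that $\varphi\ne0$. The hypothesis is stable under right translation, so we may assume that $a_\varphi(w,1)\ne0$ for some~$w$, necessarily with $Q(w)>0$. Write $W=\langle c,c'\rangle\oplus\Q w\oplus B$. Choose $u\in W^\perp$ with $Q(u)=-Q(w)$, and put
$$
V_1=W\oplus\Q u,\qquad I=\langle c,w+u\rangle.
$$
By Proposition~\ref{alldata} and Lemma~\ref{eis}, every $E(b)$ on~$V_1$ equals $\res F$ for some~$F$.

Let $P$ be the zonal harmonic of degree~$j$ with axis~$u$, so that $P(u)\ne0$. Each term of $E(b)$ is a combination of functions $\Delta(J,Z)$, and so it is defined on all of~$\cA(V)$. We claim that $\partial_PF$ is obtained by applying $\partial_P$ to $E(b)$ term by term. This is trivial for $j=0$. In general, the wave operator of the tube domain of~$V$ annihilates each $\Delta(J,Z)$ and each $\Psi(hF)$. This is clear from the Fourier expansions, because in the singular weight~$12$ the wave equation does not depend on the choice of cusp. The polynomial $P(x)$ is a polynomial in $(u,x)$ and~$Q(x)$. On solutions of the wave equation, the Laplacian of $W^\perp$ may be replaced by minus the wave operator of~$W$. Then $\partial_P$ involves only derivatives along~$V_1$, and the claim follows. By Cauchy's estimates, the differentiated series again has a majorant of moderate growth.

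Now pair this series with $\varphi$ and unfold. An isotropic plane of $V_1$ that does not lie in~$W$ has the form $\langle c_1,w_1+u\rangle$, with $c_1,w_1\in W$ orthogonal and $Q(w_1)=Q(w)$. By Witt's theorem, these planes form one $\Or^+(W)$-orbit. The stabilizer $S$ of~$I$ is generated by the translations, by $\Or(B)$, and by the torus $\GL_1$ that acts by $c\mapsto ac$ and $c'\mapsto a^{-1}c'$. The remaining planes lie in~$W$, so section~\ref{secLoc} applies.

Choose $b$ to restrict on the Levi factor to $\delta\otimes\kappa$, where $\kappa(t)=a_\varphi(w,t)$ and $\delta\in\cD$ is arbitrary. For $a\in\Af^\times$, write
$$
\delta(Z(z),a)=\sum_{m\in\Q_{>0}}d(m,a)\,\e(m(w+u,z)).
$$
Integrate first over the translations, and then over $Y={\rm Im}\,z$ against $Q(Y)^{k-3}dY$. After removing a nonzero constant, we get
$$
\sum_{m>0}m^{j-2k+3}\int_{\widehat\Z^\times}\int_{[\Or(B)]}d(m,a)\,\kappa(t)\,\overline{a_\varphi(mw,at)}\,dt\,da=0.
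$$
The indices $m$ that contribute have bounded denominators. By the Hecke bounds $d(m,a)\ll m^6$ and $a_\varphi(mw,at)\ll m^k$, the $m$-th term is $O(m^{-3})$, and so the convergence is absolute. Automorphy gives $d(m,a)=m^{12}d(1,ma)$ and $a_\varphi(mw,at)=m^ka_\varphi(w,mat)$. The identity therefore reads
$$
\int_{\Af^\times}d(1,a)\,{\mathcal B}(a)\,|a|^{-3}\,d^\times a=0,
\qquad
{\mathcal B}(a)=\int_{[\Or(B)]}\kappa(t)\,\overline{a_\varphi(w,at)}\,dt.
$$

Translating $\delta$ by the unipotent elements of $\GL(I)(\Af)$ that fix~$c$ multiplies $d(1,a)$ by $\e_\A(ax)$, with $x\in\Af$ arbitrary. So the finite measure $d(1,a){\mathcal B}(a)|a|^{-3}d^\times a$, viewed on~$\Af$, has Fourier transform~$0$. Its density is locally constant on~$\Af^\times$, and hence $d(1,1){\mathcal B}(1)=0$. But ${\mathcal B}(1)=\|\kappa\|^2>0$, and $d(1,1)=1$ when $\delta$ comes from the lattice $\Z c+\Z(w+u)$. This is a contradiction.
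\end{proof}

\section{Controlling the level\label{secLev}}

Proposition~\ref{global} says nothing about the level of~$F$. This section supplies the local statement that controls it. Fix a prime~$p$, possibly~$2$. All spaces and groups in this section are over~$\Q_p$, and all lattices are over~$\Z_p$.

Let $\Lambda\subset W$ be any even lattice, and let $K=\{h\in H:(h-1)\Lambda^\vee\subset\Lambda\}$. The lattice
$$
D=\{(x,y)\in\Lambda^\vee\oplus\Lambda^\vee(-1):x-y\in\Lambda\}
$$
is even and unimodular. By Witt cancellation, $W^\perp\cong W(-1)\oplus(9U\otimes\Q_p)$. For any such isometry, call $M=D\oplus9U$ a {\em standard lattice\/} for~$\Lambda$. It satisfies $M\cap W=\Lambda$. For a smooth representation $\pi$ of~$H$, let $\Theta(\pi)$ be the $H'$-module of coinvariants $(\Pi_p\otimes\pi)_H$.

\begin{proposition}\label{local}
Let $\pi$ be an irreducible unitary representation of~$H$ with $\pi^K\ne0$.
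\begin{enumerate}
\item If $M$ is standard, then $v\mapsto1_M\otimes v$ maps $\pi^K$ injectively to~$\Theta(\pi)$.
\item $\Theta(\pi)$ is irreducible, and it determines~$\pi$.
\end{enumerate}
\end{proposition}

The proof requires a count of lattices. For $h\in H$, let $p^{\ell(h)}$ be the order of the image of $h-1:\Lambda^\vee\to W/\Lambda$. Equivalently, $p^{\ell(h)}=[D:D\cap hD]$. So $\ell$ is $K$-bi-invariant, $\ell(h^{-1})=\ell(h)$, and $\ell$ vanishes exactly on~$K$.

\begin{lemma}\label{count}
For every $p$ and every~$\Lambda$, we have $\sum_{hK\ne K}p^{-13\ell(h)/2}<1$.
\end{lemma}

\begin{proof}
The coset $hK$ is determined by the lattice~$hD$. The quotient $C=(D+hD)/D$ is a subgroup of $W/\Lambda\cong(\Q_p/\Z_p)^5$ of order~$p^{\ell(h)}$. Let $r_i$ be the dimension of $C[p^i]/C[p^{i-1}]$. Building $C$ one layer at a time shows that at most $\prod_i\binom5{r_i}_p$ subgroups have given~$r_i$, where the factors are Gaussian binomial coefficients.

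The group $C$ determines $D+hD$ and its dual $D\cap hD$. In their quotient, $hD$ gives an isotropic complement to the image of~$D$. Any two such complements differ by an alternating form on~$C$, so there are at most $|\bigwedge^2C|=\prod_ip^{r_i(r_i-1)/2}$ of them. The sum in the lemma is therefore at most $x+x^2+\cdots$, where
$$
x=\sum_{r=1}^5\binom5r_{\!p}p^{r(r-1)/2-13r/2}=\prod_{i=0}^4(1+p^{i-13/2})-1.
$$
This is largest for $p=2$, where it is less than $0.39$. So $x/(1-x)<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
(1) Let $X$ be the sum of the diagonal of $W\oplus W(-1)$ and a maximal isotropic subspace of $9U\otimes\Q_p$, and let $J=X\cap M$. The lattice $hX\cap M$ has index $p^{\ell(h)}$ in~$hJ$, so $1_M(hJ)=\beta^{\ell(h)}$. Every $|F|$ with $F\in\Pi_p$ is bounded by a multiple of~$|1_M|$. By Lemma~\ref{count}, the integral
$$
\int_HF(hJ)\,\pi(h)^{-1}v\,dh
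$$
converges in the Hilbert space completion of~$\pi$. It is $H$-invariant in $F\otimes v$, and so it factors through~$\Theta(\pi)$. For $F=1_M$ and $v\in\pi^K$, it is a positive multiple of
$$
v+\sum_{hK\ne K}\beta^{\ell(h)}\pi(h)v.
$$
If $v\ne0$ then the sum has norm less than $\|v\|$, again by Lemma~\ref{count}. This proves~(1), and it shows that $\Theta(\pi)\ne0$.

(2) The group $H$ is the product of $\{\pm1\}$ and the split group~$\SO_5$. We use one consequence of the classification of its unitary dual (\cite{ST}; see \cite[Table~A.2]{RS}). {\em Every character of $\GL_1$ in the cuspidal support of a unitary representation has real exponent of absolute value at most~$3/2$.}

The orbits of $H\times H'$ on maximal isotropic subspaces $X$ are indexed by $i=\dim(X\cap W)\in\{0,1,2\}$. Indeed, $\dim(X\cap W^\perp)=9+i$, and $X$ is determined by these two intersections together with an anti-isometry between the associated quotients of dimension $5-2i$. The orbits give a filtration of~$\Pi_p$, as in \cite{KR}.

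For $i>0$, the graded piece is induced from a parabolic subgroup of~$H$ whose factor $\GL_i$ acts by $\chi\nu^{(9+i)/2}\circ\det$, in normalized notation. If its tensor product with~$\pi$ had nonzero coinvariants, then the cuspidal support of~$\pi$ would contain an exponent of absolute value at least~$5$. So these pieces contribute nothing.

The piece $i=0$ is unitarily induced from $(\chi\circ\det)\otimes C_c^\infty(H)$, along the parabolic subgroup of~$H'$ with Levi factor $\GL_9\times H$. Hence $\Theta(\pi)$ is a nonzero quotient of the unitary representation $\Ind((\chi\circ\det)\otimes\pi)$ of~$H'$.

Consider the Jacquet module of this last representation along the same parabolic subgroup. By the geometric lemma, the cuspidal support of the $\GL_9$ part of each constituent is a union of three sets. They are an initial part of the list $\chi\nu^{-4},\dotsc,\chi\nu^4$, the inverses of a final part of that list, and a set coming from a Jacquet module of~$\pi$. Suppose that the union is the whole list. The second set is empty, because $\chi^{-1}\ne\chi$. The third set cannot contain $\chi\nu^4$, so the first set is everything. Thus $(\chi\circ\det)\otimes\pi$ is the only such constituent, and it occurs once. By Frobenius reciprocity and unitarity, the induced representation is irreducible and determines~$\pi$.
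\end{proof}

\section{Spanning theorem\label{secSpan}}

\subsection{A commutation relation}

Let $\Lambda\subset W$ be an even lattice, and let $p\nmid2\det\Lambda$. If $M\cap W=\Lambda$ then $M/pM$ is the orthogonal sum of nondegenerate spaces $\overline W$ and $\overline W{}^\perp$, of dimensions $5$ and~$23$. Let $T_p$ and $T_p'$ be the Kneser $p$-neighbor operators of $H$ and~$H'$. They take $1_M$ to the sum of the $1_{M_x}$, where $x$ runs through the isotropic lines of $\overline W$ and of $\overline W{}^\perp$ respectively, and $M_x$ is the neighbor of $M$ along~$x$. Write $[n]=1+p+\dots+p^{n-1}$.

\begin{lemma}\label{commute}
We have $T_p'1_M=p^9\,T_p1_M+p\,[9]\,\tau(p)\,1_M$.
\end{lemma}

\begin{proof}
Evaluate at $J=X\cap M_p$, and let $\overline X=J/pJ$. Then $1_{M_x}(J)$ is $\beta^{-1}$ if $x\subset\overline X$, and it is $\beta$ otherwise. The two summands of $M/pM$ have $[4]$ and $[22]$ isotropic lines. If $\overline X$ meets the first in dimension~$i$, then it meets the second in dimension $9+i$. Since $[9+i]=[9]+p^9[i]$,
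$$
\big((T_p'-p^9T_p)1_M\big)(J)=\beta([22]-p^9[4])+(\beta^{-1}-\beta)[9]=[9](p^{13}\beta+\beta^{-1}).
$$
The last factor is $p\,\tau(p)$.
\end{proof}

\subsection{General lattices}

Every rational quadratic space of signature $(2,3)$ embeds in~$V$. So the next theorem applies to every even lattice of that signature that contains an isotropic plane.

\begin{theorem}\label{main}
Let $\Lambda\subset W$ be an even lattice, and let $k\ge12$. Every cusp form of weight~$k$ and character $\det$ for $\Ot(\Lambda)$ is a linear combination of the forms $\partial_P\Phi_M$, where $M\cap W=\Lambda$ and $P$ is harmonic of degree $k-12$.
\end{theorem}

\begin{proof}
Let $K\subset H(\Af)$ be the product of the local groups of section~\ref{secLev}. A cusp form as in the theorem extends to an element of $\cS_k(W)^K$, supported on $\Or^+(W)K$, and it is recovered by setting $h=1$. So it suffices to show that $\cS_k(W)^K$ lies in
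$$
{\mathcal R}={\rm span}\{\partial_P1_M:M\cap W=\Lambda\}\subset\cM_k(W)^K.
$$

Suppose that a nonzero $\varphi\in\cS_k(W)^K$ is orthogonal to~${\mathcal R}$. It generates a module ${\mathcal V}$ that is a finite sum of irreducible unitary representations with $K$-fixed vectors. Choose $M$ to be standard for $\Lambda$ at every prime. This is possible because $M_0$ is standard at almost every prime.

By Proposition~\ref{local} and passage to restricted tensor products, the module $(\Pi\otimes\bar\pi)_{H(\Af)}$ is irreducible under $H'(\Af)$ for each constituent $\pi$ of~${\mathcal V}$, and it determines~$\pi$. So every $H'(\Af)$-submodule of $(\Pi\otimes\overline{\mathcal V})_{H(\Af)}$ is the image of $\Pi\otimes\overline{{\mathcal V}'}$ for a submodule ${\mathcal V}'\subset{\mathcal V}$. Consider the submodule generated by $1_M\otimes\bar\varphi$. It is nonzero by Proposition~\ref{local}(1), and so the corresponding ${\mathcal V}'$ is nonzero.

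For each~$P$, the Petersson pairing $F\otimes\bar f\mapsto\langle\partial_PF,f\rangle$ factors through the coinvariants. It vanishes on $1_{h'M}\otimes\bar\varphi$ for all $h'\in H'(\Af)$, because $h'M\cap W=\Lambda$. Hence it vanishes on $\Pi\otimes\overline{{\mathcal V}'}$. This contradicts Proposition~\ref{global}.

Thus the cuspidal projection of ${\mathcal R}$ is all of $\cS_k(W)^K$. For $k>12$ the space ${\mathcal R}$ consists of cusp forms, and we are done.

Let $k=12$. By Lemma~\ref{commute}, ${\mathcal R}$ is stable under $T_p$ for $p\nmid2\det\Lambda$. As in Lemma~\ref{eis}, each element of ${\mathcal R}$ is the sum of its cuspidal projection and a series~$E(b)$. The latter has Satake parameter $\alpha_p^{\pm1}p^{\pm5}$, so its $T_p$-eigenvalue is $\lambda_p=\tau(p)(p+p^{-9})$. On cusp forms, $T_p$ has norm at most~$[4]$. By Rankin's theorem that $\tau(p)^2p^{-11}$ has mean~$1$ \cite{Ra}, we may choose $p$ with $|\lambda_p|>[4]$. Then ${\mathcal R}\supset(T_p-\lambda_p){\mathcal R}=\cS_{12}(W)^K$.
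\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $\Lambda=\Lambda_N$, and use sections~\ref{secPara} and~\ref{secPull}. Only the assertion about prime~$N$ remains. In that case the Fricke involution exchanges the two one-dimensional cusps. An antisymmetric form has constant term~$0$, so in weight~$12$ its boundary value is a multiple of~$\Delta$. Hence $\cS_{12}(\KN)^-$ has codimension at most~$1$ in $\cM_{12}(\KN)^-$. The Leech lattice has a vector of norm~$2N$, necessarily regular. Its product begins $\Delta(\tau)+O(\xi^N)$, and so it is not a cusp form.
\end{proof}

\section{Applications\label{secApp}}

\subsection{Antisymmetric denominators}

To pass from a symmetric form to an antisymmetric one, we need an antisymmetric product of small weight. The one below is modeled on the free fermion construction of the holomorphic vertex operator algebra of type $A_{1,2}^{16}$; compare the weight~$8$ products of \cite{Sch,SWW}. We verify directly what we need.

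Index the coordinates of $\Z^{16}$ by ${\mathbb F}_2^4$. Let $h$ run through the $30$ affine hyperplanes, and let $h'$ be the complement of~$h$. Call $v\in\Z^{16}$ {\em admissible\/} if every sum $\sum_{i\in h}v_i$ is even. Equivalently, $v$ reduces modulo~$2$ to a word of the extended Hamming code.

\begin{lemma}\label{fermion}
Let $v\ne0$ be admissible, with $\sum v_i^2=2N$ and with exactly $d$ coordinates equal to~$0$. There is a holomorphic antisymmetric product $\BL(\psi_v)$ of weight $8+d$ and level~$N$.
\end{lemma}

\begin{proof}
In terms of the even Jacobi theta functions, put
$$
A_h=\eta(\tau)^{-12}\,\theta_3(\tau,0)^4\prod_{i\in h}\theta_3(\tau,v_iz),
$$
and define $B_h$ and $C_h$ in the same way from $\theta_4$ and~$\theta_2$. Set
\begin{equation}\label{psiv}
32\,\psi_v=AA'+BB'+CC'+\sum_h\big(A_hB_{h'}+C_hA_{h'}-C_hB_{h'}\big),
\end{equation}
where $AA'=A_hA_{h'}$ is independent of~$h$, and likewise for $BB'$ and~$CC'$. Up to the exponential factor for the index, ${\rm SL}_2(\Z)$ permutes $A_h$, $-B_h$, $-C_h$, in the same way for every~$h$. The right side of \eqref{psiv} is symmetric under these permutations. Admissibility gives the elliptic transformation law. So $\psi_v$ is a weakly holomorphic Jacobi form of weight~$0$ and index~$N$.

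By the triple product formula, $(AA'+BB'+\sum_hA_hB_{h'})/32$ is the average of
$$
q^{-1}\prod_i\prod_{n\ge1}(1+s_iq^{n-1/2})(1+s_iq^{n-1/2}\zeta^{v_i})(1+s_iq^{n-1/2}\zeta^{-v_i})
$$
over the group of $32$ sign vectors $(s_i)$ given by affine functions on~${\mathbb F}_2^4$. Averaging keeps or deletes each monomial, so the result has nonnegative integral coefficients. So do $C_h/16$ and $(A_{h'}-B_{h'})/2$, which are $O(q)$ and $O(1)$. Thus $\psi_v$ has nonnegative integral coefficients, and
$$
\psi_v=q^{-1}+16+\sum_i(\zeta^{v_i}+\zeta^{-v_i})+O(q).
$$
Now the Gritsenko--Nikulin product theorem, as stated in \cite[Theorem~5.1]{PSY}, applies with $A=2$ and $D_0=1$. It gives a holomorphic antisymmetric product whose weight is half the constant term $16+2d$.
\end{proof}

\subsection{Weights $2$, $3$, and $4$}

\begin{proof}[Proof of Theorem~\ref{thmB}]
It suffices to find a holomorphic product $\BL(\psi)$ of weight $12-k$ and level~$N$, of each symmetry type. Indeed, for $f\in\cS_k(\KN)^\epsilon$ one of the two types puts $f\,\BL(\psi)$ in $\cS_{12}(\KN)^-$. Then we apply Theorem~\ref{thmA} and divide.

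Consider the symmetric type. Every integer greater than~$33$ is a sum of five positive squares. So $2N=d_1^2+\dots+d_\ell^2$ with all $d_i>0$, both for $\ell=7$ and for $\ell=8$. The theta block $\phi=\eta^{24-3\ell}\prod_i\vartheta(\tau,d_iz)$ is a holomorphic Jacobi form of weight $12-\ell$, index~$N$, and $q$-order~$1$. By \cite[Theorem~1.1]{GPY}, $\BL(-(\phi|V_2)/\phi)$ is holomorphic and symmetric, of the same weight. Multiplying two such products gives the weights $8$, $9$, and~$10$.

For the antisymmetric type, use Lemma~\ref{fermion} with $d=4-k$. The Hamming code has words of weights $12$ and~$10$. Give $v$ twelve odd coordinates if $N$ is even, and ten if $N$ is odd. Make $d$ of the other coordinates~$0$. Make the rest~$2$, changing one of them to~$4$ if this is needed to get $\sum v_i^2\equiv2N\bmod8$. When the odd coordinates all equal~$1$, the sum $\sum v_i^2$ is at most~$46$, and hence it is at most~$2N$. By Gauss's theorem on triangular numbers, enlarging three of the odd coordinates adds any desired nonnegative multiple of~$8$.
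\end{proof}

For example, $f_{461}$ is symmetric, and $922=7\cdot1^2+4\cdot2^2+3^2+7^2+29^2$. Let $v$ have these fourteen nonzero coordinates, with the ten odd ones placed on a Hamming code word. The form $\psi$ in the introduction is~$\psi_v$. Its product has weight~$10$ and leading theta block $0^{20}1^72^43^17^129^1$, in the notation of \cite{PSY}.

\subsection{Higher level}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\Gamma=\Ot(t\Lambda_1)$. For sufficiently divisible~$t$, this group is neat and has trivial determinant. Its elements come from integral symplectic matrices that are scalar modulo~$4N$. So $\Gamma$ lies in the given group, and the squares of the ten even theta constants are weight~$1$ modular forms for~$\Gamma$. These squares have no common zero on the Satake compactification \cite{Ig}. They are Borcherds products for a lattice commensurable with~$\Lambda_1$ \cite{OS}, and hence for $t\Lambda_1$ when $t$ is sufficiently divisible.

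Choose four linear combinations $g_1,\dotsc,g_4$ of these squares with no common zero. Let $X$ be a smooth projective toroidal compactification for~$\Gamma$. The line bundle $\lambda$ of weight~$1$ forms on~$X$ is nef and big, and $\cS_k(\Gamma)=H^0(X,K_X+(k-3)\lambda)$. The Koszul complex of the~$g_i$ resolves $K_X+(k-3)\lambda$ by sums of the bundles $K_X+(k-3-i)\lambda$ for $1\le i\le4$. For $k\ge8$ these have no higher cohomology, by Kawamata--Viehweg vanishing. Therefore
$$
\cS_k(\Gamma)=\sum_{i=1}^4g_i\,\cS_{k-1}(\Gamma),\qquad k\ge8.
$$
Theorem~\ref{main} places $\cS_{12}(\Gamma)$ in the span of the holomorphic Borcherds products for~$t\Lambda_1$. These are closed under multiplication, so induction on~$k$ completes the proof.
\end{proof}

\end{document}
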